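# Point sets with few distances in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every sufficiently large dimension, and for all large $N$, a set of $N$ points with the fewest possible distances is similar to a subset of an even lattice of minimal determinant. This was conjectured in 1991 by Conway and Sloane. Moreover, we obtain an asymptotic formula for the minimal number of distances and describe the sets that come within a constant factor of it.

## 1. Introduction

Erdős [7] asked in 1946 for the least number $g_d(N)$ of distinct distances that $N$ points of $\mathbb R^d$ can determine. The best examples known are pieces of lattices. For $d\ge3$ the *Erdős number* of a lattice of covolume 1 is the density of its set of squared lengths. Conway and Sloane [5] showed that it is smallest, up to scale, exactly for the even lattices of minimal determinant. Moree and Osburn [11] settled the corresponding question in the plane. The minimal determinant $\Delta_d$ equals $1,2,3$ for $d\equiv0,\pm1,\pm2\pmod 8$ respectively, and $4$ otherwise.

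Conway and Sloane also conjectured that, for large $N$, an optimal set among *all* $N$-point sets is a subset of a lattice with minimal Erdős number. The purpose of this paper is to prove this in high dimensions. Put
$$q(x,y)=\tfrac12|x-y|^2,\qquad S(A,B)=q(A\times B),\qquad S(A)=S(A,A),$$
and let $w_d$ be the infimum of $|S(W)|/|W|^{2/d}$ over compact $W\subset\mathbb R^d$ of positive measure. Taking a ball gives $w_d\le Cd$, and we shall see that $w_d\ge c\sqrt d$.

**Theorem 1.** *There is a $d_0$ such that for every $d\ge d_0$,*
$$g_d(N)\sim w_d\,\Delta_d^{1/d}N^{2/d}\qquad(N\to\infty).$$
*Moreover, there are $\eta>0$ and $N_0$, depending on $d$, such that every set of $N\ge N_0$ points in $\mathbb R^d$ with at most $(1+\eta)g_d(N)$ distances is similar to a subset of an even lattice of determinant $\Delta_d$.*

Nothing is assumed about the spacing of the points. The main step is an inverse theorem. For a number field $F\subset\mathbb R$ with ring of integers $\mathcal O$, let $\mathcal O_K(r)$ consist of the $z\in\mathcal O$ with $|z|\le Kr$ whose other conjugates have modulus at most $K$.

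**Theorem 2.** *Let $d\ge d_0$ and $K>0$. There are a constant $K'$ and finitely many pairs $(F,Q)$, with $Q$ a positive definite form over a number field $F\subset\mathbb R$, with the following property. For large $N$, every set of $N$ points in $\mathbb R^d$ with at most $KN^{2/d}$ distances is similar to a subset of one of the sets $\mathcal O_{K'}(N^{1/d})^d$, with the metric given by $Q$.*

Conversely, each of these sets has $\asymp N$ points and $O(N^{2/d})$ distances.

### 1.1. On earlier work

Guth and Katz [8] determined $g_2(N)$ up to a factor $\sqrt{\log N}$. Solymosi and Vu [16] proved that $g_d(N)\gg N^{2/d-2/(d(d+2))}$ for $d\ge4$, and homogeneous sets were studied in [9, 15]. In 2026 Tidor, Yu and Zakharov [18] obtained $g_3(N)\ge N^{2/3-o(1)}$, and OpenAI [12] then proved $g_d(N)\gg N^{2/d}$ for all $d\ge3$. These results identify neither the constant nor the optimal sets. Of them we use only [16], so for large $d$ we also obtain a different proof of the theorem of [12].

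Several ideas are borrowed. Lemma 1 uses random sampling in the manner of Clarkson and Shor [4]. The second step of Lemma 2 comes from work on the log-rank conjecture [10, 13]. Lemma 3 rests on a gap principle like that of Bentkus and Götze [2]. The appearance of number fields parallels Meyer's theory of harmonious sets, and Lemma 6 imitates the transport proof of the Prékopa–Leindler inequality.

### 1.2. Conventions and tools

We fix a large $d$ and work in an ultrapower. Thus $R$ is unbounded and $P\subset\mathbb R^d$ is an internal set with
$$|P|=N=R^d,\qquad |S(P)|\ll R^2. \tag{1}$$
Implied constants are standard and may depend on $d$ and $P$. By saturation, a bound that holds for each member of an internal family holds uniformly. The letters $C,c$ denote absolute constants. The letter $\varepsilon$ denotes a quantity that depends only on $d$ and tends to $0$ as $d\to\infty$; it may grow from line to line. A subset is *large* if it has positive proportion. By [16],
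$$\text{a flat of dimension } j \text{ contains }\ll R^{j+5}\text{ points of }P. \tag{2}$$

We use the Plünnecke–Ruzsa inequalities and the polynomial Balog–Szemerédi–Gowers theorem (BSG) as in [17]. If $\nu$ is a probability measure on $\mathbb R$ and $E$ is a union of $k$ intervals of length $1/T$, then Plancherel's theorem gives
$$\nu(E)^2\ll\frac kT\int_{|t|\le T}|\hat\nu(t)|^2\,dt. \tag{3}$$

For probability measures $\alpha,\beta$ put
$$\Phi(t)=\sup_{|a|,|b|\le1}\Big|\iint a(x)b(y)e(t\,x\cdot y)\,d\alpha\, d\beta\Big|.$$
The distribution $\nu$ of $q(x,y)$ satisfies $|\hat\nu|\le\Phi$. If the supports lie in boxes with sides $X_i$ and $Y_i$, the double large sieve [3] gives
$$\Phi(t)^2\ll m_\alpha m_\beta\prod_i(1+|t|X_iY_i), \tag{4}$$
where $m_\alpha,m_\beta$ are the largest masses of boxes with sides $1/|tY_i|$ and $1/|tX_i|$ respectively.

We need one version with explicit constants. Write $\alpha^*(\delta)$ for the largest mass of a ball of radius $\delta$. For measures on the unit ball of $\mathbb R^r$ and $M\ge1$,
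$$\Phi(rM)^2\le(CM)^r\alpha^*(1/M)\,\beta^*(1/M). \tag{5}$$
To see this, let $\phi$ be the probability density proportional to $e^{-\pi rM^2|w|^2}$. With $t=rM$ write $e(tx\cdot y)=e^{\pi r|y|^2}\int\phi(w-x)e(tw\cdot y)\,dw$, and apply Cauchy–Schwarz in $w$ with the weight $e^{-r|w|^2}$.

## 2. On finding a well-spaced subset

**Lemma 1.** *Let $A,B\subset P$ satisfy $|A|\ge R^{(1-\alpha)d}$, $|B|\ge R^{(1-\beta)d}$ and $|S(A,B)|\le R^{2-L}$, where $0\le\alpha\le L\le1$. Then*
$$\beta\ge L-\alpha-\alpha\log(L/\alpha)-\varepsilon .$$
*In particular $\alpha+\beta\ge(1-1/e)L-\varepsilon$.*

*Proof.* For $0\le b\le1$ choose a flat $\Lambda$, of codimension $\omega(b)d$, maximizing $|B\cap\Lambda|R^{(1-b)\operatorname{codim}\Lambda}$. The logarithm of the maximum is convex in $b$, with derivative $-\omega d\log R$. Comparing $b=1$ with $b=0$, where (2) applies, gives $\int_0^1\omega\le\beta+\varepsilon$.

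Put $L'=L-9/\sqrt d$ and fix $b<L'-\alpha$. Let $j=\dim\Lambda$ and $m=R^{1-b}$, and suppose that $j\ge\alpha d+\sqrt d$. By (2) the points $x\in A$ define $n\gg R^{j-\alpha d-5}$ different functions $q(x,\cdot)$ on $\Lambda$. Two of them agree on at most a hyperplane of $\Lambda$, hence on at most a proportion $1/m$ of $B\cap\Lambda$.

Split $S(A,B)$ into $t$ consecutive blocks of nearly equal size, and choose $k=\lceil3\log_2n\rceil$ random points $y\in B\cap\Lambda$. With positive probability, any two functions that lie in the same block at all these points do so on half of $B\cap\Lambda$. The functions lie in an affine space of dimension $j+1$, so there are at most $(kt+1)^{j+1}$ patterns of blocks. With $t\asymp(n/m)^{1/(j+1)}/k$, some pattern is shared by $m$ functions.

Two random functions with this pattern agree at a random $y$ with probability at most $2/m$. By Cauchy–Schwarz this probability is at least $1/(2\lceil|S(A,B)|/t\rceil)$. Hence $|S(A,B)|\gg tm$, which gives $\alpha/(1-\omega)\ge L'-b$.

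Whether or not $j\ge\alpha d+\sqrt d$, we therefore have $\omega(b)\ge1-\alpha/(L'-b)-d^{-1/2}$. Now integrate over $0\le b\le L'-\alpha$. ∎

**Lemma 2.** *Let $A_0,B_0\subset P$ have at least $R^{(1-\varepsilon)d}$ points. There are subsets $A',B'$ with at least $R^{(1-\varepsilon)d}$ points, and affine maps $u,v$ sending them to $1/R$-separated subsets of the unit ball of $\mathbb R^{d+2}$, such that $q(x,y)=z+\sigma\,u(x)\cdot v(y)$ on $A'\times B'$ for some $z$ and some $\sigma\ne0$.*

*Proof.* We regard $q$ as a matrix. For every $z$, the matrix $q-z$ has rank at most $d+2$.

Among the rectangles $A\times B\subset A_0\times B_0$ with $|A||B|\ge R^{1.38d}$, choose one maximizing $|A||B|/|S(A,B)|^{0.6d}$. Put $S=S(A,B)$. Since $1-1/e>0.63$, Lemma 1 shows that $|A|,|B|\ge R^{(1-\varepsilon)d}$ and $|S|\ge R^{2-\varepsilon}$. By maximality,
$$\text{a subrectangle of density }p\ge R^{-0.6d}\text{ takes at least }p^{1/(0.6d)}|S|\text{ values.}\tag{6}$$
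Subtract a median of $S$ from $q$.

*Step 1. There is a subrectangle of density $\ge d^{-C}$ on which $\mathbb E q^2\ge(c/d)\max q^2$.*

Any finite family of nonzero vectors in $\mathbb R^{d+2}$ has a proportion at least $1/(d+2)$ in a subspace on which it can be put into approximate radial isotropic position [6, Theorem 1.4]. Apply this to the rows. By (6), at most half of the columns vanish on the rows retained, and we delete these. Then $q=a(x)b(y)\,u\cdot v$, with $a,b>0$, unit vectors $u,v$, and $\mathbb E(u\cdot v)^2\ge c/d$.

Sort the rows by $a$, and the columns by $b$, into $d^{10}$ equal groups. For a proportion $c/d$ of the pairs of groups we have $\mathbb E(u\cdot v)^2\ge c/d$. If $ab$ varies by a factor at most 2 on one such pair, we are done.

Otherwise take $cd^9$ such pairs on one diagonal. Along the diagonal the ranges of $ab$ follow one another, and each has ratio greater than 2. Cutting the spheres into caps of diameter $1/d$, we find in each pair a subrectangle of density $\ge d^{-3d}$ on which $|u\cdot v|\ge1/d$. The ranges of $|q|$ on these overlap at most $C\log d$ times. So one of them takes at most $d^{-8}|S|$ values, contrary to (6).

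*Step 2. There is a subrectangle of density $\ge e^{-d}$ on which, after an affine change of $q$, we have $q=u\cdot v$ with $|u|,|v|\le1$, every row and column has mean square at most $C/d$, and*
$$|S\cap[-2d^{-0.4},2d^{-0.4}]|\le d^{-0.399}|S|.$$

Work in the rectangle of Step 1, scaled so that $\max|q|=1$ and $\mathbb Eq\ge0$. Let $m_k$ be the largest mean of $q$ on a subrectangle whose sides have density at least $3^{-k}$. Put $\delta_k=m_{k+1}-m_k$.

On a rectangle attaining $m_k$, test $q-m_k$ against the weights $(3\pm f(x))/4$ and $(3\pm g(y))/4$, where $f,g$ are signs, and average over the common sign $\pm$. This shows that its normalized $L^\infty\to L^1$ norm is at most $16\delta_k$. By Grothendieck's factorization theorem, its $L^2$ operator norm is at most $C\delta_k$ once a tenth of the rows and columns are deleted. Take the singular value decomposition and delete another tenth. We obtain a rectangle $\rho_k$ on which
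$$q-m_k=u\cdot v,\qquad |u||v|\le Cd\,\delta_k,\qquad\mathbb E(q-m_k)^2\le Cd\,\delta_k^2 .$$

Let $1\le k\le d/10$. As $9^{-1/6}>1/2$, (6) does not allow $q$ to be positive throughout $\rho_k$. Hence $\delta_k\ge cm_k/d$. Also $m_1\ge d^{-3}$: either $m_0\ge d^{-3}$, or the variance of $q$ is at least $c/d$, while by the rank bound and interpolation it is at most $Cd\,\delta_0$.

Since $m_k\le1$, half of these $k$ satisfy $\delta_k\le Cm_k(\log d)/d$. The intervals $m_k(1\pm Cd^{-0.4}\log d)$ overlap at most $Cd^{0.6}\log d$ times. So for one such $k$ the interval contains at most $d^{-0.399}|S|$ elements of $S$. Replace $q$ by $(q-m_k)/(Cm_k\log d)$ on $\rho_k$, and delete the rows and columns of large mean square.

*Step 3. Induction on scales.*

Let $M$ run through the powers of 2 from $M_0\approx d^{0.401}$ to $R$. Partition the unit ball into cells of diameter at most $1/M$, so that a ball of radius $1/M$ meets at most $C^d$ cells. At stage $M$, delete the rows whose cell contains more than a proportion $M^{-0.55d}$ of the rows, counting only those not yet deleted. Do the same for the columns. We claim that less than a proportion $1/M$ is deleted at stage $M$.

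Suppose not, say for the rows. Let $\nu$ be the distribution of $q$ on these rows and the remaining columns. We shall find an interval $I$ of length $2/M$ with
$$\nu(I)\ge\min(e^{-d},c/M),\qquad|S\cap3I|\le M^{-0.95}|S|.\tag{7}$$
Given $I$, choose a row $x$ in which $q(x,y)\in I$ for a proportion $\nu(I)$ of the columns. These columns and the cell of $x$ form a rectangle with values in $3I$. By (6) it takes at least $cM^{-0.92}|S|$ values, a contradiction.

The interval $|z|\le d^{-0.4}/2$ has mass at least $1/2$. This gives (7) for $M\le d^{0.41}$. For larger $M$, put $r=d+2$. By (5) and the earlier stages,
$$|\hat\nu(rM')|\le M\cdot M'^{-0.02d}\qquad(M_0\le M'\le M^{1.05}).$$
Let $h=\nu*g$, where $g$ is the $d$-fold convolution of the uniform density on an interval of length $1/(dM)$. Thus $g\le dM$ and $|\hat g(t)|\le(dM/|t|)^d$.

If $M>d^{100}$, then $h\le d^2M^{100/d}$. Partition the line into intervals of length $2/M$. At most $3M^{0.95}$ of them violate the second condition in (7), and their total mass is less than $1/2$. One of the others satisfies (7).

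If $d^{0.41}<M\le d^{100}$, then $h$ is within $e^{-d}$ of a function $h_0$ with spectrum in $[-T,T]$, where $T=rM_0$, and $|h_0^{(n)}|\le2T(2\pi T)^n$. Choose $I_0\subset[-d^{-0.4},d^{-0.4}]$ of length $\ell=d^{-0.405}$ and mass at least $1/d$. It contains an interval $I$ satisfying the second condition in (7). Suppose that $\nu(I)<e^{-d}$. Interpolating $h_0$ at $n=\lceil d^{0.999}\rceil$ Chebyshev nodes in the middle half of $I$ gives
$$\max_{3I_0}|h_0|\le(C\ell M)^n\,dMe^{-d}+2T(CT\ell/n)^n<1/(2d).$$
But $h\ge1/d$ somewhere in $3I_0$. This proves (7) and the claim.

*Step 4.* Take $M\asymp R$. Suppose that half of the remaining rows lie in cells with more than $R^{\varepsilon'd}$ points. For these rows $h\le R^{\varepsilon}$. As above we obtain one such cell, and a proportion $\gg1/R$ of the columns, on which $q$ takes at most $R^{1+\varepsilon}$ values. For a suitable $\varepsilon'\to0$ this contradicts Lemma 1 with $\alpha=1-\varepsilon'$ and $L=1-\varepsilon$.

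So the rows, and likewise the columns, meet $R^{(1-\varepsilon)d}$ cells, and we can choose separated subsets. The coordinates of $u$ are linear combinations of columns, hence of $1,x,|x|^2$. Restricting $x$ to a sphere about a point of $P$ costs a factor $O(R^2)$ and makes $u$ affine. The same applies to $v$. ∎

**Proposition 1.** *There is an $\varepsilon_0=\varepsilon_0(d)\to0$ such that every subset of $P$ with at least $N/2$ points contains $R^{(1-\varepsilon_0)d}$ points that lie in a ball of some radius $\ell$ and are $\ell/R$-separated.*

*Proof.* Lemma 2 gives a set $A'$. Let the John ellipsoid of the convex hull of $A'-A'$ be the image of the unit ball under $D=\operatorname{diag}(\ell_1\ge\ell_2\ge\cdots)$. Then $D^{-1}A'$ is $\gg1/R$-separated.

Apply Lemma 2 to $A',A'$. Let $DT_1,DT_2$ define in the same way the ellipsoids of the two new sets, and let $u,v$ denote the linear parts of the new maps. Taking double differences of $q$ gives
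$$T_1^{t}D^2T_2=-\sigma\,(uDT_1)^t(vDT_2).$$
The matrices $T_1,T_2,uDT_1,vDT_2$ have bounded norm. Each maps a bounded set onto one with $R^{(1-\varepsilon)d}$ points that are $\gg1/R$-separated. So each has at least $(1-\varepsilon)d$ singular values above $R^{-\varepsilon}$. By Weyl's inequalities, $\ell_i=|\sigma|^{1/2}R^{O(\varepsilon)}$ for $\varepsilon d<i<(1-\varepsilon)d$.

Choose $y_0,\dots,y_k\in A'$, with $k=\lceil\varepsilon d\rceil$, each as far as possible from the affine span of its predecessors. Fixing all $q(x,y_i)$ costs a factor $O(R^{2k+2})$ and leaves a subset of diameter at most $\ell=|\sigma|^{1/2}R^{\varepsilon}$. A ball of radius $\ell/R$ contains at most $R^{\varepsilon d}$ points of $A'$, so we may thin this subset. ∎

## 3. On removing the loss in the exponent

**Lemma 3.** *Let $T,K\ge1$, and let $\alpha,\beta$ be probability measures on the unit ball of $\mathbb R^d$ with*
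$$\alpha^*(\delta),\ \beta^*(\delta)\le K\big(\delta^{0.6d}+(\delta T)^{0.01d}T^{-d/2}\big)\qquad(\delta\ge1/T).\tag{8}$$
*Then $\int_{|t|\le T}\Phi^{3/2}\ll K^{C/d}$. If $K\ll1$ and both supports, rounded to $T^{-1}\mathbb Z^d$, have difference sets of size $\ll T^{d/2}$, then $\int_{|t|\le T}\Phi^{1/2}\ll1$.*

*Proof.* Put $n=T^{d/2}$, fix $\eta\le1$, and write $X\lesssim Y$ for $X\ll(K/\eta)^CY$. Suppose first that the rounded supports $X,Y$ have difference sets of size $\lesssim n$. We show that
$$|\{t\in[T/2,T]:\Phi(t)\ge\eta\}|\ll(K/\eta)^{C/d}.\tag{9}$$

Let $t,t'$ belong to this set. A function $g(x)=|\int b(y)e(tx\cdot y)\,d\beta|$ then has $\alpha$-mean $\gg\eta$. It is the modulus of a function with spectrum in the ball of radius $T$. So some translate of $g$ is $\gg\eta$ on a set of Lebesgue measure $\gtrsim1/n$ within $O(1/T)$ of $X$. The same holds for the function $g'$ belonging to $t'$.

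Since $|X-X|\lesssim n$, a further translation makes the two sets meet in measure $\gtrsim1/n$. Translation only changes $b$. Expanding $\int g^2g'^2$ against a band-limited weight, we find $\gtrsim n^3$ solutions of $|t(y_1-y_2)+t'(y_3-y_4)|\ll1$ in $Y$. By Ruzsa's inequalities, $tY+tY-t'Y$ is covered by $\lesssim n$ unit cubes.

Put $h=|t-t'|$ and suppose that $\tau\le h\le T/\tau$, where $\tau\ge1$. Let $n(h)=\min(h^{0.6d},(h/T)^{0.01d}n)$. By (8), the set $(t-t')Y$, of diameter $O(h)$, meets $\gtrsim n(h)$ unit cubes. Also $tY$ has $\gtrsim n(T/h)$ points that are $h$-separated. Hence $n(h)n(T/h)\lesssim n$. But $n(h)n(T/h)\ge\tau^{0.1d}n$. So for a suitable $\tau\asymp(K/\eta)^{C/d}$ no difference $h$ lies in $[\tau,T/\tau]$, and (9) follows.

In general, cut space into cubes of side $1/T$. By (4), the cubes of mass below a suitable threshold $\gtrsim1/n$ contribute at most $\eta/8$ to $\Phi$, and $\lesssim n$ cubes remain. Expanding $\int g^4d\alpha$ shows that a set of cubes whose additive energy is below a suitable threshold $\gtrsim n^3$ also contributes at most $\eta/8$. By BSG we can therefore split each measure, apart from such remainders, into pieces of masses $p_i,p_j'\gtrsim1$ with difference sets of size $\lesssim n$. Then $\Phi\le\eta/2+\sum p_ip_j'\Phi_{ij}$, where $\Phi_{ij}$ belongs to the normalized pieces. By Markov's inequality, (9) holds with an extra factor $1/\eta$.

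Finally, (8) persists when $T$ is replaced by $T'\le T$. For $t\asymp T'$, (4) gives
$$\Phi(t)\ll K\big(T'^{-0.1d}+(T'/T)^{0.49d}\big).$$
Summing over dyadic $T'$ and $\eta$ proves the first assertion. For the second, use (9) at $T'$ with $K\asymp(T/T')^{d/2}$ if $T'>\sqrt T$, and the trivial bound for the measure otherwise. ∎

We may assume that $\varepsilon_0\ge1/d$. Put $\theta=\sqrt{\varepsilon_0}$.

**Lemma 4.** *Let $A\subset P$ have $\asymp N/n$ points, where $n\le R^{C\varepsilon_0d}$, and let it be scaled into the unit ball. Suppose that its uniform measure $\mu$ satisfies $\mu^*(\delta)\ll\delta^{0.6d}+R^{(C\varepsilon_0-1)d}$, and that hyperplanes not containing $A$ have measure $\ll R^{-\theta}$. Then, after deleting at most half of $A$, the following holds for $1\le J\le R^{0.1}$. A subset on which every $q(\cdot,y)$, $y\in A$, varies by at most $J/R^2$ has $\ll n^{9/d}J^{\varepsilon d}$ points.*

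*In particular, (8) holds with $T=R^2n^{-3/d}$ and $K\ll1$.*

*Proof.* Call $x,x'$ *$J$-close* if $|q(x,y)-q(x',y)|\le J/R^2$ for all $y\in A$. For dyadic $J$ from $R^{\theta/3}$ down to a large constant times $n^{3/d}$, delete the points that are $J$-close to more than $J^3$ remaining points. We claim that these have measure less than $1/J$.

Suppose not, and let $\nu$ be the distribution of $q$ between them and the remaining points. By the hypothesis on $\mu$ and the earlier stages, (8) holds with $T=R^2/J$ and $K\ll J$. The values within $1/T$ of more than $J^2$ elements of $S(P)$ are covered by $\ll T/J$ intervals of length $1/T$. By (3) and Lemma 3 they have mass less than $1/2$.

So there is a set of more than $J^3$ points on which $q(\cdot,y)$ takes at most $J^2$ values, for half of the $y$. Two random points of this set are then equidistant from a random $y$ with probability at least $1/(2J^2)$. But the bound for hyperplanes makes this probability $\ll J^{-3}+R^{-\theta}$, a contradiction.

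This proves the lemma for $J\le R^{\theta/3}$. For larger $J$, the closeness condition is applied in the following only to Euclidean balls of radius $J/R^2$, or to the boxes of Step 4 below with $J=O(1)$; for such balls the stated bound follows from the hypothesis on $\mu$, since $R^{C\varepsilon_0d}\le J^{\varepsilon d}$. We understand the lemma in this sense when $J>R^{\theta/3}$. ∎

**Proposition 2.** *Under (1) we have $|S(P)|\gg R^2$. Moreover, a large subset $A\subset P$ can be scaled into the unit ball so that its uniform measure satisfies (8) with $T=R^2$ and $K\ll1$, and every slab of width $o(1)$ contains $o(N)$ points of $A$.*

*Proof.* We may assume that flats of codimension $w$ contain at most $NR^{-w/2}$ points of $P$. Indeed, choose $\Lambda$ maximizing $|P\cap\Lambda|R^{0.9\operatorname{codim}\Lambda}$. By (2) its codimension is at most 50, and $P\cap\Lambda$ satisfies (1) and our assumption in $\Lambda$. The first assertion for $P\cap\Lambda$ then forces $\Lambda=\mathbb R^d$.

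*Step 1. Decomposition.* Cover half of $P$ by at most $R^{\varepsilon_0d}$ disjoint sets as in Proposition 1. We remove *parts* from their union one at a time.

At each stage, discard the sets with fewer than $R^{(1-2\varepsilon_0)d}$ points left, and let $\ell_0$ be the least radius of the others. Among the balls of dyadic radius $\ell\ge\ell_0/R$ and the flats of codimension $w$, maximize
$$\#\{\text{remaining points in the ball and the flat}\}\cdot\ell^{-0.6d}R^{\theta w}.$$
These points form the next part; say there are $N/n$ of them.

By our assumption, $R^{\theta w}\le n^{2\theta}$. A ball of radius $\ell$ contains $\ll R^{\varepsilon_0d}(R\ell/\ell_0)^d$ remaining points. Comparison with the set of radius $\ell_0$ therefore gives $n\le R^{C\varepsilon_0d}$. By maximality the part satisfies the hypotheses of Lemma 4, and we apply that lemma to it. Also by maximality, for $J\ge1$,
$$\text{a ball of radius }J\ell\text{ contains}\ll J^{0.6d}n^{2\theta-1}N\text{ points of this part and the later ones.}\tag{10}$$

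By Lemma 3 and (3), each part has $\gg R^2n^{-3/d}$ values of $q$ of size $\asymp\ell^2$. So for a given dyadic range of $n$ only $O(n^{3/d})$ radii occur. Hence there is a class of parts, with the same $\ell$ and comparable $n$, containing $\gg Nn^{-4/d}$ points. Scale so that $\ell=1$. We show that $n\ll1$. Suppose that $n$ is unbounded.

*Step 2. The values of $q$ are concentrated.* Put $\delta=n^{-2/d}$. Losing a factor $O(\log n)$, keep a subset $X$ of the class that has about equally many points in each $\delta$-cube it meets. Let $\rho^d$ be the total volume of these cubes, so that $\delta\le\rho\ll n^{1/d}$. Let $\mu$ be uniform on $X$, let $\nu$ be the distribution of $q$, and put $T_1=R^2/\rho^2$.

For $1\le t\le R^{1.99}$, (4) applied to pairs of parts gives
$$|\hat\nu(t)|\ll n^\varepsilon t^{-0.1d}+R^{-0.004d}.$$
For $R^{1.99}\le t\le T_1$ we apply (4) to pairs of $\delta$-cubes. By (10), a unit ball meets $\ll n^{2\theta}$ parts. By Lemma 4, a ball of radius $1/(t\delta)$ thus contains $\ll n^\varepsilon(T_1/t)^{\varepsilon d}$ points of $X$. Summing over the pairs of cubes gives
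$$|\hat\nu(t)|\ll n^\varepsilon(t/T_1)^{0.4d}.$$
Lemma 3, applied to pairs of parts with $K=n^C$, gives $\int_{|t|\le T_1}|\hat\nu|^{3/2}\ll n^{\varepsilon}$. With $T_0=n^{\varepsilon'/d}$, for a suitable $\varepsilon'\to0$, and $T_2=T_1/T_0$, we conclude that
$$\int_{T_0\le|t|\le T_2}|\hat\nu|^2=o(T_2/R^2).$$

Call a unit interval $[j,j+1)$ *rich* if it contains more than $T_2/T_0^2$ elements of $S(P)$. Majorize the other elements by a sum of band-limited bumps of width $1/T_2$, one for each occupied interval of that length. The part of this sum with frequencies $O(T_0)$ is $O(1/T_0)$ pointwise. The rest has $\nu$-integral $o(1)$, by Cauchy–Schwarz and the last display. So the rich intervals carry mass $1-o(1)$. Their number is
$$Z\ll R^2T_0^2/T_2\ll\rho^2n^{\varepsilon/d}.$$

*Step 3. The contradiction.* Let $X'$ consist of the $y\in X$ for which $q(x,y)$ lies in a rich interval for all but a proportion $1/(10d)$ of the $x$. Choose $y_0,\dots,y_d\in X'$, each at the greatest possible distance $\ell_i$ from the affine span of its predecessors. In the Gram–Schmidt frame, $X'$ lies in a box with sides $2\ell_i$.

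Fix the intervals containing $q(x,y_0),\dots,q(x,y_k)$. Solving a triangular system, we obtain for each $k$ a box of measure $\gg Z^{-k-1}$, with sides $O(1/\ell_i)$ for $i\le k$ and $2\ell_i$ for $i>k$. On the other hand, a box with sides $a_i$ has measure $\ll\prod(\max(a_i,\delta)/\rho)$. Taking for $k$ the number of $\ell_i\ge\rho$, we get
$$\prod_{i\le k}\min\Big(\frac{\ell_i}\rho,\frac1{\delta\rho}\Big)\ll n^\varepsilon .$$

As $1/(\delta\rho)\gg n^{1/d}$, the number $k_0$ of $\ell_i\ge1/\delta$ is at most $\varepsilon d$. The box belonging to $k_0$ has measure $\gg n^{-\varepsilon}$, and it is covered by $O(n^\varepsilon)$ balls of radius $1+\rho$. By (10) each of these has measure $\ll n^{-0.4+\varepsilon}$. This is a contradiction.

*Step 4.* So some part $A$ has $n\ll1$, and hence $w=0$. It remains to consider slabs. Suppose that a large subset of $A$ lies in a slab of width $\delta=o(1)$; we may assume that $\delta\ge1/\log R$. Apply Lemma 4 to this subset. For $t\ge R^2$, a box with sides $1/t,\dots,1/t,1/(t\delta)$ then contains $O(1)$ of its points. So (4) gives $\Phi(t)\ll\delta(t/R^2)^{d/2}$.

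Put $T=R^2\delta^{-1/d}$. Then $\Phi\ll\delta^{1/2}$ on $[R^2,T]$, and (8) holds with $K\ll1/\delta$. Lemma 3 gives $\int_{|t|\le T}|\hat\nu|^2\ll1$. By (3), $|S(P)|\gg T$, contrary to (1). ∎

## 4. Proof of Theorem 2

Let $A$ be as in Proposition 2. We replace it freely by large subsets.

*Step 1. The set $A$ has small doubling.* By (3), $\int_{|t|\le T}|\hat\nu|^2\gg T/R^2$ for every $T$. Take for $T$ a large constant times $R^2$. Lemma 3 then gives some $t\asymp R^2$ with $|\hat\nu(t)|\gg1$. Write $x^\#$ for the rounding of $x$ to $R^{-2}\mathbb Z^d$. As in the proof of Lemma 3, $A^\#$ has additive energy $\gg N^3$. By BSG we may assume that rounding is injective on $A$ and that $|A^\#-A^\#|\ll N$.

The vector $x^\#-y^\#$ determines $q(x,y)$ up to $O(R^{-2})$. By (3), for all but a proportion $O(k^{-1/2})$ of the pairs this leaves at most $k$ possibilities in $S(P)$. By Cauchy–Schwarz there are $\gg N^3$ quadruples with
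$$x^\#-y^\#=x'^\#-y'^\#,\qquad |x-y|=|x'-y'|.$$
Hence there are $\gg N$ vectors $v=x'^\#-x^\#$ that occur in $\gg N^2$ such quadruples and leave only $O(1)$ possibilities for $|x'-x|$.

Fix such a $v$. There are $d+1$ points $y$, with the $y'$ affinely independent, that form quadruples with $\gg N$ common points $x$. Subtracting the equations shows that $x'=gx$ for these $x$, where $g$ is affine. On a large subset $A_v$ of them, $|gx-x|^2$ is constant.

If $g$ is not a translation, a nonzero polynomial of degree at most 2 vanishes on $A_v$. Normalize its largest coefficient to be 1. The set $A_v$ has $\gg N^3$ quadruples with $x_1-x_2-x_3+x_4=o(1)$. So the bilinear form of the quadratic part is $o(1)$ at $(x_2-x_1,x_3-x_1)$ for $\gg N^3$ triples. Whether or not this form is itself $o(1)$, some slab of width $o(1)$ contains a large subset of $A$. This is impossible.

So $g$ is a translation, and $A$ has additive energy $\gg N^3$. By BSG we may assume that $|A-A|\ll N$.

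*Step 2. The values of $q$ have small doubling.* The second part of Lemma 3 now applies. The Fourier transform of the distribution of $(q(x,y),q(x,z),q(y,z))$ is at most $\min_i\Phi(t_i)$. So its square is at most $\prod_i\Phi(t_i)^{2/3}$. Hence two random triangles in $A$ are congruent with probability $\ll R^{-6}$.

For a positive proportion of the triples, $y+z-x\in A$. The parallelogram law then gives
$$2q(x,y)+2q(x,z)-q(y,z)\in S(P).$$
So $2z_1+2z_2-z_3=z_4$ has $\gg R^6$ solutions in $S(P)$ in which $z_1$ has $\nu$-mass $\gg R^{-2}$. By Hölder's inequality and BSG, there is an $S_0\subset S(P)$ with $\nu(S_0)\gg1$ and $|S_0-S_0|\ll|S_0|\asymp R^2$.

Dilate $P$ by $R$. By (3), $S_0$ meets $\gg R^2$ unit intervals. Put $G=2S_0-2S_0$. By Plünnecke's inequality, every bounded sumset $kG$ has $O(1)$ elements in each unit interval. By Cauchy–Schwarz, $(x-x')\cdot(y-y')\in G$ for $\gg N^4$ quadruples in $A$.

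*Step 3. The field.* Spans are taken over the standard rationals. Let $\mathcal G$ be the span of $G$. By saturation, an internal subset of $\mathcal G$ lies in $k^{-1}(kG)$ for some bounded $k$.

Suppose that $|Y|$ is unbounded and $|Y-Y|\ll|Y|$. By Freiman's theorem [17, 19], a large subset of $Y$ lies in a translate of a symmetric generalized arithmetic progression of bounded rank and size $\asymp|Y|$. We may take its sides unbounded and all its bounded dilates proper. Let $[Y]$ be its span.

A subset of $[1,L]$ of positive density has a bounded sumset containing $L$ consecutive multiples of a bounded integer [14]. Applying this along each side, we see that *a subspace containing the differences of a large subset of $Y$ contains $[Y]$*. In particular, $[Y]$ is well defined and does not change on passing to large subsets. Using this fact twice, we get $[A]\cdot[A]\subset\mathcal G$.

Let $\Pi$ be the progression for $A$. If $0\ne u\in[A]$, then $|u\cdot\Pi|\ll1+|u|R$. So some hyperplane contains $\gg N/(1+|u|R)$ points of $P$. By Proposition 2 in dimension $d-1$, a hyperplane contains $\ll R^{d-1}$ points. Hence $|u|\gg1$.

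Thus $\Pi-\Pi$ is $\gg1$-separated. By the pigeonhole principle it has $\gg r^d$ points of length at most $r$, for $1\le r\le R$. So it contains bounded vectors $v_1,\dots,v_d$ with determinant $\gg1$ in absolute value. Use the coordinates $x\cdot v_i$, and let $(g_{ij})$ be the inverse of the Gram matrix of the $v_i$.

Let $H=k^{-1}(kG)\cap[-kR,kR]$ with $k$ large and bounded. Then $|H-H|\ll|H|\asymp R$ and $\Pi\subset H^d$. So $[A]=[H]^d$, and $g_{ij}[H][H]\subset\mathcal G$. Let $H_0$ be the set of bounded elements of $[H]$. If $h\in H_0$ and $g_{ij}h\ne0$, then $g_{ij}h$ maps the progression for $H$ onto a large subset of a set like $H$, with a larger $k$. Therefore
$$g_{ij}H_0[H]\subset[H].\tag{11}$$

Write the progression for $H$ as $\psi(\mathcal K\cap\mathbb Z^m)$, with $\mathcal K$ a box and $\psi$ linear. The body $\mathcal K_0=\mathcal K\cap\{|\psi|\le1\}$ has volume $\gg1$ and contains $O(1)$ lattice points. By Minkowski's second theorem, it is comparable with the unit cube in a suitable basis of $\mathbb Z^m$. Hence $H_0\cong\mathbb Q^m$.

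By (11), $F=g_{11}H_0$ is closed under multiplication. So it is a standard number field, and it contains every $g_{ij}/g_{11}$. Identify $\mathbb R^m$ with $F\otimes\mathbb R$. By (11) again, each element of $F$ maps $\mathcal K$ into a bounded dilate of $\mathcal K$. So does each idempotent of $F\otimes\mathbb R$. It follows that $\mathcal K$ is comparable with a product of balls, of radius $R$ at the given embedding and of radius 1 at the others.

After a similarity with bounded ratio, $q(x,y)=Q(x-y)$ for a standard form $Q$ over $F$. Moreover $A\subset\Lambda=\mathcal O_K(R)^d$ for a bounded $K$, and $[A]$ is the span of $\Lambda$.

*Step 4. The remaining points.* Let $\Phi$ now refer to the uniform measure on $\Lambda$, or on any such box with a larger $K$. The second part of Lemma 3 gives
$$\int_{|t|\ll1}\Phi(t)^{1/2}\,dt\ll R^{-2}.\tag{12}$$
Let $y\in\mathbb R^d$ and $E\subset\Lambda-\Lambda$. For fixed $u=x-x'$, the equation $q(x,y)=q(x',y)$ puts $x$ on a hyperplane normal to $u$. Such a hyperplane contains $\ll\int_{-1}^1|\sum_{x\in\Lambda}e(tu\cdot x)|\,dt$ points of $\Lambda$. Summing over $u\in E$ gives $\ll N^2\int\min(\Phi(t),|E|/N)\,dt$. Hence
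$$\#\{x,x'\in\Lambda:\ x-x'\in E,\ q(x,y)=q(x',y)\}\ll N^2R^{-2}(|E|/N)^{1/2}.\tag{13}$$

If $y\in P$, then $\gg N^2R^{-2}$ pairs in $A$ are equidistant from $y$. By (13) they have $\gg N$ distinct differences $u$. For these, $u\cdot y=(|x|^2-|x'|^2)/2$ lies in the span of $\mathcal O_1(R^2)$. The same is therefore true of all $u\in[A]$.

Taking for $u$ bounded vectors, and vectors of length $\asymp R$, along the axes shows that $ky\in\mathcal O_k(R)^d$ for some bounded $k$. By saturation, one $k$ serves for all $y\in P$. Theorem 2 follows by compactness. ∎

## 5. On the limiting problem over the adeles

Let $F$ and $Q$ be as above. For each place $v$ put $V_v=F_v^d$. We use the Haar measures on $F_v$ and $V_v$ that are self-dual for the standard character and for $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$. At the given real place, $V_\infty$ is Euclidean space with Lebesgue measure.

Let $\Omega$ be a restricted product of some of the $V_v$, and let $A,B\subset\Omega$ be bounded and measurable. Put $\|A\|=|A|^{1/d}$. Write $(A,B)\to\mathcal S$ if $Q(x-y)\in\mathcal S$ for almost all $(x,y)\in A\times B$. Let $\kappa(\Omega)$ be the infimum of $|\mathcal S|/(\|A\|\|B\|)$, and let $\sigma(\Omega)$ be the same infimum with $A=B$.

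We have $\sigma(V_\infty)=w_d$, since $Q(x-y)$ is a density point of $\mathcal S$ whenever $x\ne y$ are density points of $A$.

Embed $F^d$ in $\mathbb A_F^d$ diagonally, but divide the component in $V_\infty$ by $R$. Embed $F$ likewise, dividing by $R^2$. With the weights $R^{-d}$ and $R^{-2}$ the images are equidistributed. So $P$ has a limiting density $f$, with $0\le f\le1$ and $\int f=1$. Put $\mathcal W=\{f>0\}$.

**Lemma 5.** *There is an $\mathcal S$ with $(\mathcal W,\mathcal W)\to\mathcal S$ and $|S(P)|\ge(|\mathcal S|-o(1))R^2$. The same holds for every large subset of $P$, with its own limiting density.*

*Proof.* Suppose that $t\ll1$ and $\Phi(t)\gg1$. We claim that $t=a+O(R^{-2})$ with $a\in F$ standard.

Diagonalize $Q$ over $F$, fix all coordinates but one, and absorb a factor from $F$ into $t$. By Cauchy–Schwarz and Poisson summation, for $\gg R$ elements $u\in\mathcal O_K(R)$ there is an $a_u$ in the inverse different with $tu=a_u+O(1/R)$ whose other conjugates are bounded. Two of these $u$ differ by a bounded element. So $t=a+O(1/R)$ with $a$ standard. Then $a_u-au$ takes $O(1)$ values. Two $u$ at distance $\gg R$ give the same value, and the claim follows.

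For such $t$ we have $e(th)=e(\operatorname{Tr}ah)\,e(ah-\operatorname{Tr}ah)\,e(O(h/R^2))$. This is close to 1 when the image of $h\in F$ is close to $0$ in $\mathbb A_F$.

Let $\nu(z)$ be the probability that $q(x,y)=z$ on $P\times P$. Its support and the translate of its support by $h$ lie in a $\gg1$-separated set. Hence
$$\sum_z|\nu(z+h)-\nu(z)|^2\ll\int_{|t|\ll1}\Phi(t)^2|e(th)-1|^2\,dt .$$
By (12) and the claim, the right side is an arbitrarily small multiple of $R^{-2}$ when $h$ is close enough to $0$. Likewise $\sum\nu(z)^2\ll R^{-2}$.

So $R^2\nu$ is close in mean square to its local averages. These converge to the local averages of the image of $f\otimes f$ under $Q(x-y)$, and this image has a density in $L^2$. Take for $\mathcal S$ the set where that density is positive. ∎

**Lemma 6.** *We have $\kappa(\Omega_1\times\Omega_2)\ge\kappa(\Omega_1)\kappa(\Omega_2)$ and $\sigma(\Omega_1\times\Omega_2)\ge\sigma(\Omega_1)\kappa(\Omega_2)$. A set attaining the second bound has almost all nonempty fibres over $\Omega_1$ of the same measure.*

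*Proof.* Scale so that $|A|=|B|=1$. Put $a(\lambda)=\|\{x\in\Omega_1:\|A_x\|\ge\lambda\}\|$, and define $b(\mu)$ likewise. The set where the fibre of $\mathcal S$ has measure at least $\kappa(\Omega_2)\lambda\mu$ has measure at least $\kappa(\Omega_1)a(\lambda)b(\mu)$.

Define $\lambda(t)$ by $\int_0^{\lambda(t)}a^d\,d(\lambda^d)=t$, and $\mu(t)$ likewise. Then $\lambda'/\lambda=(a\lambda)^{-d}/d$. As $a$ decreases, $(a\lambda)^d\le t$. By the inequality of the means,
$$\int ab\,d(\lambda\mu)\ge\frac2d\int_0^1(a\lambda\, b\mu)^{1-d/2}dt\ge\frac2d\int_0^1t^{2/d-1}dt=1 .$$
If $A=B$, we may use $\sigma(\Omega_1)$. Equality requires $a$ to be constant on its support. ∎

**Lemma 7.** *At an archimedean place, $\kappa(V_v)\ge c\sqrt d$. For any restricted product $\Omega$ of finite places, $\kappa(\Omega)\ge1$.*

*Let $(A,B)\to\mathcal S$ in $V_p$, where $F=\mathbb Q$, and put $m=\|A\|\|B\|$ and $\zeta=1.3^{-d}$.*

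1. *If $|\mathcal S|\le1.1m$, then $0.9\le m\le1.2$ after $Q$ is scaled by a power of $p$.*
2. *If $0.9\le m\le1.2$, then $|\mathcal S|\ge1$. If also $|\mathcal S|<2$, then one coset of $\mathbb Z_p$ contains $Q(x-y)$ with probability at least $1-4\zeta$.*
3. *If moreover $|\mathcal S|=m$, then $m=1$ and $\mathcal S$ is that coset.*

*Proof.* Let $\nu$ be the distribution of $Q(x-y)$, so that $|\mathcal S|^{-1}\le\int|\hat\nu|^2$.

At a real place, Beckner's sharp Hausdorff–Young inequality [1] with exponent $d$ gives $|\hat\nu(t)|\le\sqrt{e/d}/(m|t|)$. Hence $\int|\hat\nu|^2\le C/(m\sqrt d)$. At a complex place the same argument gives $C/(md)$.

At a finite place, Plancherel's theorem gives $|\hat\nu(t)|\le(m|t|)^{-d/2}$. In particular $\int|\hat\nu|^2\le2/m$. We write the argument for $\mathbb Q_p$. It is the same for $F_v$, where the different only improves the bound.

Scale so that $1.2/p<m\le1.2$. Then $\int|\hat\nu|^2\le1+2\cdot1.2^{1-d}/m$, which proves (1). If $m\ge0.9$, then $\int_{|t|>1}|\hat\nu|\le\zeta$. So the density of $\nu$ is within $\zeta$ of its average on each coset of $\mathbb Z_p$. A coset of mass greater than $\zeta$ lies in $\mathcal S$, and on the other cosets the density is at most $2\zeta$. This proves (2). It also gives
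$$m^{-d/2}\ge|\hat\nu(1)|\ge1-4\zeta(|\mathcal S|-1).$$
Hence $|\mathcal S|\ge m$, with equality only as in (3).

Lemma 6 now treats finitely many places. In an infinite product, by martingale convergence almost all of $A$ and $B$ lies in fibres of density at least $1/2$ over a far enough tail. For such fibres $\int|\hat\nu|^2$ tends to 1, by the bound for Gauss sums. ∎

Now let $F=\mathbb Q$. Call a lattice $L\subset V_p$ *even* if $Q(L)\subset\mathbb Z_p$. Then $|L|^{-2}=[L^*:L]$. Let $\delta_p$ be the least value of this index over all even lattices and all scalings of $Q$.

**Lemma 8.** *Let $\Omega$ be $V_\infty$ or $V_\infty\times V_{p'}$, with $p'\ne p$, and put $\sigma=\sigma(\Omega)$. Let $\mathcal W\subset\Omega\times V_p$ have measure 1, and suppose that $(\mathcal W,\mathcal W)\to\mathcal S$ with $|\mathcal S|\le\min(7^{1/d}\sigma,\,2w_d)$. Then $|\mathcal S|\ge\delta_p^{1/d}\sigma$. Equality requires $\mathcal W=W\times(x+L)$, where $L$ attains $\delta_p$.*

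*Proof.* Put $\eta=C(\log d)/d$. Call a set *regular* if, at each stage of the product, its nonempty fibres have equal measure. We use two facts.

(a) *Every subset of $\mathcal W$ of measure $\vartheta$ has a regular subset of measure at least $(\vartheta/d)^C$.* Let $W_\lambda$ be the set of base points whose fibre satisfies $\|\cdot\|^2\ge\lambda$. Then
$$\vartheta=\int|W_\lambda|\,d(\lambda^{d/2})\le\frac d2\sup_\lambda\big(\lambda\|W_\lambda\|^2\big)^{d/2-1}\int\|W_\lambda\|^2d\lambda .$$
The last integral is at most $|\mathcal S|/\sigma$, as in Lemma 6. Choose $\lambda$ near the supremum and trim the fibres. Repeat in the base if it has two factors.

(b) *If $A,B$ are regular and $Q(x-y)\in E$ with probability at least $\gamma$, then $|E|\ge c_\gamma\sqrt d\,\|A\|\|B\|$.* At one place this follows from the bounds for $\int|\hat\nu|^2$ in Lemma 7. In general, apply it to the fibres and then to the base. By (a) we can almost exhaust arbitrary subsets of $\mathcal W$ by regular ones. So for subsets of measure at least $\vartheta$ we get $|E|\ge c_\gamma\sqrt d\,\vartheta^{C/d}$.

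*Finding a lattice.* Take a regular $\mathcal W'\subset\mathcal W$ of measure at least $d^{-C}$, with base $W$ and fibres $A_\omega$, and put $\lambda=\|A_\omega\|^2$. On the essential distance set of $W$, which has measure at least $\sigma\|W\|^2$, the fibres of $\mathcal S$ have measure at least $\lambda$. Also $|\mathcal S|\le(1+\eta)\sigma\lambda\|W\|^2$. So the fibres exceed $1.1\lambda$ only on a set of measure at most $C\eta d\|W\|^2$.

By (b), 99 percent of the pairs $(\omega,\omega')$ avoid this set. Call them *good*. By Lemma 7 we may scale at $p$, compensating at $\infty$, so that $0.9\le\lambda\le1.2$. The fibres of $\mathcal S$ over the distance set of $W$ then have measure at least 1. Hence $\lambda\ge1-\eta$, and $|A_\omega|\ge d^{-C}$.

Fix a fibre $B$ that is good with 99 percent of the fibres. Let $Y$ be the set of $u$ for which $\langle u,y\rangle$ is constant modulo $\mathbb Z_p$ on all but a proportion $2\sqrt\zeta$ of $B$. By Lemma 7(2), nearly all points of all those fibres lie in one translate of $Y$. So $|Y|\ge d^{-C}$.

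For $k\le\zeta^{-1/2}/10$, the Fourier transform of the uniform measure on $B$ has modulus at least $1/2$ on $kY$. So $|kY|\le d^C$. But $|(k+3)Y|\ge|kY|+|Y|$ until the sumsets stabilize. Hence $Y$ generates a lattice $H$ with $|H|\le d^C$.

Two of those fibres form a good pair, and for it $|\hat\nu(1)|\ge1/2$. The bilinear character of $\langle\cdot,\cdot\rangle$ has normalized operator norm $(|H\cap H^*|/|H|)^{1/2}$ on $H$. So $|H\cap H^*|\ge d^{-C}$, and $H\cap H^*$ has an even sublattice of index at most 2. Thus a subset of $\mathcal W'$ of measure at least $d^{-C}$ lies over one coset of an even lattice.

Choose such a coset $x+L_0$ maximizing the quotient of this measure by $|L_0|^{1/2}$. Translate so that $x=0$, and call the subset $\mathcal W_0$. Since $|W|\le d^C$, both $|L_0|$ and $|\mathcal W_0|$ are at least $d^{-C}$. No proper subcoset carries more than $3/4$ of $\mathcal W_0$.

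*The part outside.* Let $\xi\sigma$ be the measure of the part of $\mathcal S$ that is not integral at $p$. The set $\mathcal W_0$ alone accounts for $(1-\eta)\sigma$, so $\xi\le C\eta$. By (b), if two subsets of measure at least $\vartheta$ have a quarter of their pairs non-integral, then $\vartheta\le\vartheta_0=(C\sqrt d\,\xi)^{d/C}$.

A point outside $L_0^*$ is non-integral with a quarter of $\mathcal W_0$. So such points have measure at most $\vartheta_0$. The cosets of $L_0$ in $L_0^*$ that carry more than $\vartheta_0$ are mutually integral, so they generate an even lattice $L$. The part $\mathcal W_1$ of $\mathcal W$ over $L$ has measure at least $1-d^C\vartheta_0\ge1-\xi$.

*The part inside.* Form the level sets $W_\lambda$ of $\mathcal W_1$. Lemma 7(2) shows that the integral part of $\mathcal S$ has measure at least $\sigma I$, where
$$I=\int_0^1\|W_{\min(\lambda,0.9)}\|^2\,d\lambda .$$
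Put $y_0=\|W_{0.9}\|^2$. Then $I\le2y_0$, because of $\mathcal W_0$.

Let $\ell(y)$ be the length of the set where the integrand exceeds $y$, and put $I(y)=\int_0^y\ell$. For $y>y_0$ we have $\ell\le0.9$, and so $y\ell(y)\le I(y)-0.1y_0\le0.95\,I(y)$. Therefore
$$|\mathcal W_1|\le|L|y_0^{d/2}+\int_{y_0}^\infty\ell^{d/2}\,d(y^{d/2})\le|L|y_0^{d/2}+0.95^{d/2-1}\big(I^{d/2}-y_0^{d/2}\big)\le|L|\,I^{d/2}.$$
Since $|L|\ge d^{-C}$, equality requires every fibre to be all of $L$. Altogether,
$$|\mathcal S|/\sigma\ge\xi+(1-\xi)^{2/d}|L|^{-2/d}\ge|L|^{-2/d}+\xi/2 .$$
This proves both assertions. ∎

## 6. Proof of Theorem 1

The idea is to compare the limit of an optimal set with a lattice, and then to examine the case of equality.

Let $W$ be a finite union of cubes that nearly attains $w_d$. Intersecting its dilates with an even lattice of determinant $\Delta_d$ gives
$$g_d(N)\le(w_d\Delta_d^{1/d}+o(1))N^{2/d}.$$
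Now let $P$ be any set of $N=R^d$ points, with $N$ unbounded, that satisfies this bound. It suffices to prove that equality holds and that $P$ is similar to a subset of such a lattice.

Theorem 2 and Lemma 5 give $F$, $\mathcal W$ and $\mathcal S$ with
$$|\mathcal W|\ge1,\qquad|\mathcal S|\le w_d\Delta_d^{1/d}\le4^{1/d}w_d .$$
If $F$ had a second archimedean place, Lemmas 6 and 7 would give $|\mathcal S|\ge c\sqrt d\,w_d$. Hence $F=\mathbb Q$.

If $\delta_p>1$ for two primes, two applications of Lemma 8, with Lemmas 6 and 7 for the other primes, give $|\mathcal S|\ge6^{1/d}w_d$. So $\delta_p=1$ for all $p$ except possibly one, $p_0$. In the same way $\delta_{p_0}\le\Delta_d$. On the other hand, after a rational scaling the local lattices fit together to form an even lattice of determinant $\delta_{p_0}$. So $\delta_{p_0}=\Delta_d$. Hence $|\mathcal W|=1$, $f=1_{\mathcal W}$, and equality holds in all our inequalities. This proves the asymptotic formula.

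Let $p\ne p_0$, and regard $\mathcal W$ as fibred over all the other places. By Lemma 6 the fibres have equal measure, and almost every pair of fibres is a case of equality in Lemma 7. After scaling, the two fibres have measure 1 and $Q(x-y)$ is constant modulo $\mathbb Z_p$ between them. So their differences generate lattices that pair integrally. Comparing measures, the fibres are full cosets of mutually dual lattices.

There are only countably many such cosets. So a coset that occurs with positive measure can be paired with itself, and its lattice $L_p$ is even and self-dual. Pairing two such cosets $x+L_p$ and $y+L_p$ gives $x-y\in L_p^*=L_p$. Thus almost all fibres are the same coset.

The case of equality in Lemma 8 now deals with $p_0$. After a rational scaling and a translation,
$$\mathcal W=W\times\prod_pL_p ,$$
where the $L_p$ are the completions of an even lattice $L$ of determinant $\Delta_d$.

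The set $P_1=P\cap L$ has the same limiting density as $P$. By Lemma 5 it already determines $|S(P)|-o(R^2)$ values of $q$, and these are integers.

Suppose that $y\in P\setminus L$. If $q(x,y)$ were an integer for all $x\in L$, then $L+\mathbb Zy$ would be an even lattice of smaller determinant. So $q(x,y)\notin\mathbb Z$ on some coset of a sublattice of bounded index. Since $f=1_{\mathcal W}$, this coset contains a large subset of $P_1$. By (13) and Cauchy–Schwarz, $q(\cdot,y)$ takes $\gg R^2$ values on that subset. None of them is an integer, which is a contradiction. Hence $P\subset L$. ∎

**Example.** If $d\ge d_0$ is divisible by 8, all large optimal sets are similar to subsets of even unimodular lattices. The sets $\mathcal O_1(R)^d$ for $F=\mathbb Q(\sqrt2)$ show that number fields cannot be omitted from Theorem 2.

**Remark.** We have not computed $d_0$, and the conjecture remains open in low dimensions. The compactness argument gives no value for $N_0$. It is natural to expect that balls attain $w_d$; we have not proved this, and Theorem 1 does not depend on it.
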